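\documentclass[12pt]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newenvironment{pf}
{\noindent\textbf{Proof: }}
{\hfill\textbf{ Q.E.D.}\medskip}

\newcommand{\bP}{\mathbb{P}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\mult}{\operatorname{mult}}

\title[Global Seshadri Constants]{Global Seshadri Constants
and Varieties of Picard Number One}
\author{Claude}
\date{Autonomous unpublished manuscript}

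\begin{document}

\begin{abstract}
In this article we determine which real numbers
are global Seshadri constants of ample line bundles
on smooth complex projective varieties:
they are exactly the roots of positive rational numbers.
Each of them occurs for the ample generator
of a variety whose Picard group is $\bZ$.
We also list, for each $n\geq 3$, all Seshadri constants at points
of smooth $n$-folds of Picard number one.
The examples are weighted hypersurfaces,
and we control all of their points at once
by degenerating them to a non-normal image of projective space.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}
Let $X$ be a complex projective variety of dimension $n$
and let $L$ be an ample line bundle on it.
The \emph{Seshadri constant} of $L$ at a point $y$ is
\[
\eps(L;y)=\inf_{C\ni y}\frac{L\cdot C}{\mult_y C},
\]
where $C$ runs over the irreducible curves through $y$.
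It is also the largest $t$ for which $L-tE$ is nef
on the blowup of $X$ at $y$, with $E$ the exceptional divisor.
The \emph{global Seshadri constant} of $L$
and the \emph{Seshadri constant of $X$} are
\[
\eps(L)=\inf_{y\in X}\eps(L;y)
\quad\text{and}\quad
\eps(X)=\inf_{L\text{ ample}}\eps(L).
\]

For every effective cycle $V$ of dimension $k\geq1$ on $X$ one has
\begin{equation}
\label{upper}
\eps(L;y)^k\,\mult_y V\leq L^k\cdot V,
\end{equation}
and by the theorem of Campana and Peternell \cite{CP}
equality holds for some subvariety $V$ through $y$;
see \cite{steffens} and \cite[Proposition 5.1.9]{laz}.
Hence, as Steffens observed,
$\eps(L;y)$ is a root of a rational number.
The problem is to decide which of these roots actually occur.

Miranda's examples \cite[Example 5.2.1]{laz} show that $\eps(L)$
can be arbitrarily small;
they are fibrations with a very singular fiber.
The global constant is rational on abelian surfaces \cite{BS}
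and on Enriques surfaces \cite{szemberg},
and on surfaces it has been expected to be rational in general
(see the introduction of \cite{HR}).
Irrational Seshadri constants were first found in 2026,
on rational surfaces \cite{LU1}, \cite{MMSZ},
and then on surfaces of Picard number one \cite{rollenske}, \cite{cao}.
These are square roots, taken at very general points.
There the function $\eps(L;y)$ is largest,
so that these examples leave $\eps(L)$ undetermined.

Our main result is the following.

\begin{theorem}
\label{global}
Let $n\geq3$ and $1\leq k\leq n-1$,
and let $\alpha>0$ satisfy $\alpha^k\in\bQ$.
Then there are a smooth projective $n$-fold $X$ with $\Pic(X)\cong\bZ$,
an ample line bundle $L$ on $X$, and a point $x\in X$ such that
\[
\eps(L)=\eps(L;x)=\alpha .
\]
If $k=n-1$, then $L$ can be taken to generate $\Pic(X)$.
\end{theorem}

\begin{corollary}
\label{spectrum}
For a real number $\alpha>0$ the following are equivalent:
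\begin{itemize}
\item[(a)] $\alpha^k\in\bQ$ for some integer $k\geq1$;
\item[(b)] $\alpha=\eps(L)$ for an ample line bundle $L$
on a smooth projective variety;
\item[(c)] $\alpha=\eps(X)$ for a smooth projective variety $X$
of Picard number one.
\end{itemize}
\end{corollary}

For the constants at individual points
we obtain the list in each dimension.

\begin{theorem}
\label{local}
Fix $n\geq3$. A real number $\alpha>0$ is the Seshadri constant
of an ample line bundle at a point
of a smooth projective $n$-fold of Picard number one
if and only if either $\alpha^k\in\bQ$ for some $1\leq k\leq n-1$,
or $\alpha^n\in\bZ$.
\end{theorem}

We do not obtain the corresponding list of global constants
in a fixed dimension.
If $\alpha^n$ is an integer and no smaller positive power is rational,
Theorem \ref{global} realizes $\alpha$ as a global constant
in dimension $n+1$, and we do not decide whether dimension $n$ suffices.
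For $n\geq3$ this is the only case left out.
We prove nothing about surfaces.

The irrationality in Theorem \ref{global} comes from
the recent solution by OpenAI of Nagata's conjecture
and of its higher-dimensional analogue
\cite{openai1}, \cite{openai2}, \cite{openai3}.
We use it in the following form, for which see \cite[Theorem 1.1]{ito2}.
(The case $k=1$ is trivial.)

\begin{theorem}
\label{nagata}
Let $p_1,\ldots,p_r$ be very general points of $\bP^k$, with $r\geq3^k$.
Then every irreducible curve $C\subset\bP^k$ satisfies
$\deg C\geq r^{-1/k}\sum_i\mult_{p_i}C$.
\end{theorem}

\section{Weighted Hypersurfaces and Their Degenerations}

In this section we fix the ambient spaces,
and show that a lower bound valid at all points of one hypersurface
passes to all points of a very general one.

Let $w_0,\ldots,w_{n+1}$ be pairwise coprime positive integers
(several of them may equal $1$),
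and let $P=\bP(w_0,\ldots,w_{n+1})$.
Let $U\subset\bC^{n+2}$ be the complement of the origin
and of the coordinate axes of weight greater than $1$.
The group $\bC^*$ acts freely on $U$.
The quotient $P^\circ$ is therefore smooth,
it is the complement of finitely many coordinate points in $P$,
and $\cO(1)$ is a line bundle on it.
We write $A$ for this bundle and for its restrictions.

If a hypersurface $X\subset P$ of degree $D$ lies in $P^\circ$,
then $A$ is ample on $X$ and
\begin{equation}
\label{degree}
A^n\cdot X=D/(w_0\cdots w_{n+1}).
\end{equation}
If moreover $X$ is smooth and $n\geq3$, then
\begin{equation}
\label{pic}
\Pic(X)=\bZ\cdot A;
\end{equation}
see \cite{mori}.
(The affine cone over $X$ is a hypersurface of dimension at least four,
smooth away from its vertex,
and so it is factorial by Grothendieck's theorem.)
We write $\eps(X,A;y)$ when the hypersurface has to be named.

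\begin{lemma}
\label{semicont}
Let $\Lambda$ be a linear system of hypersurfaces of $P$,
and let $X_0\in\Lambda$ be irreducible, reduced,
and contained in $P^\circ$.
Suppose that $\eps(X_0,A;y)\geq\alpha>0$ for every $y\in X_0$.
Then for very general $X\in\Lambda$ we have
$\eps(X,A;y)\geq\alpha$ for every $y\in X$.
\end{lemma}

\begin{pf}
Let $\Lambda^\circ\subset\Lambda$ be the open set of members
contained in $P^\circ$, and let
$T=\{(X,y): X\in\Lambda^\circ,\ y\in X\}$;
it is proper over $\Lambda^\circ$.
For $(X,y)\in T$ let $Z_{X,y}$ be the full preimage of $X$
in the blowup of $P^\circ$ at $y$.
It is the union of the blowup of $X$ at $y$
and of the exceptional divisor $E\cong\bP^n$.
Blowing up the diagonal of $P^\circ\times P^\circ$
exhibits the $Z_{X,y}$ as the fibers of a proper morphism $Z\to T$,
and $A$ and $\cO(E)$ as restrictions of line bundles on $Z$.

Fix a rational number $t$ with $0<t<\alpha$.
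The class $A-tE$ is ample on $E$.
It is ample on the blowup of $X_0$ at any point $y$,
because there $A-\alpha E$ is nef
and $A-t'E$ is ample for all small $t'>0$.
So it is ample on every $Z_{X_0,y}$.
Ampleness on the fibers of a proper morphism is an open condition
\cite[Theorem 1.2.17]{laz},
so the set of $(X,y)$ where it fails is closed in $T$.
The image of this set in $\Lambda^\circ$ is closed
and does not contain $X_0$.
It remains to remove these images for all rational $t\in(0,\alpha)$.
\end{pf}

Note that $X_0$ is allowed to be much more singular than $X$.
The same openness gives the following standard fact
(compare \cite{oguiso}).

\begin{lemma}
\label{attained}
If $L$ is ample on a smooth projective variety $X$,
then $\eps(L)=\eps(L;y)$ for some $y\in X$.
\end{lemma}

\begin{pf}
For rational $t>0$ the set $\{y:\eps(L;y)>t\}$ is open,
being the set where $L-tE$ is ample on the blowup.
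If the infimum were not attained,
these nested open sets, for $t>\eps(L)$, would cover $X$.
One of them would then be all of $X$, which is absurd.
\end{pf}

\section{A Hypersurface with Many Sheets through One Point}

We now construct the degenerate hypersurface $X_0$.
Fix $n\geq3$ and $1\leq k\leq n-1$, and set
\[
s=n-k,\qquad \lambda_0=(n+1)^n,\qquad \lambda=(n+1)\lambda_0 .
\]
Fix also positive integers $c$ and $r$ such that
\begin{equation}
\label{hyp}
r\geq\lambda^k,\qquad\text{and either}\quad c=1\quad\text{or}\quad s=1.
\end{equation}
Let $\Pi\subset\bP^n$ be a $k$-plane,
cut out by linear forms $\ell_1,\ldots,\ell_s$,
and let $p_1,\ldots,p_r$ be very general points of $\Pi$.
Choose distinct primes
\[
a_0,\ldots,a_{k+1}>r(n+1)+\binom{\lambda_0+n}{n},
\]
and let $P=\bP(1,\ldots,1,a_0,\ldots,a_{k+1})$,
with coordinates $z_1,\ldots,z_s$ of weight $1$
and $x_0,\ldots,x_{k+1}$ of weights $a_0,\ldots,a_{k+1}$.
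It has dimension $n+1$. Put
\[
x=(0:\cdots:0:1:\cdots:1)\in P^\circ .
\]
We will map $\bP^n$ to $P^\circ$ so that all the $p_i$ go to $x$,
while every other fiber stays short.
The bound on the fibers rests on an effective form
of Tougeron's principle that a map germ is finite in general \cite{tougeron}.

\begin{lemma}
\label{jets}
Let $1\leq d\leq n$, and let $\fm$ be the maximal ideal
of $R=\bC\{u_1,\ldots,u_d\}$.
There is a closed subset $B\subset(\fm/\fm^{\lambda_0+1})^d$
of codimension at least $n+1$ such that
$R/(h_1,\ldots,h_d)$ has length at most $\lambda_0$
whenever the jet of $(h_1,\ldots,h_d)$ is not in $B$.
\end{lemma}

\begin{pf}
Let $B$ be the set of jets for which
$R/((h)+\fm^{\lambda_0+1})$ has length greater than $\lambda_0$.
It is a closed cone.
Off $B$ we have $\fm^{\lambda_0}\subset(h)+\fm^{\lambda_0+1}$,
hence $\fm^{\lambda_0}\subset(h)$ by Nakayama's Lemma,
and the bound on the length follows.

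The tuples $(g(u_1),\ldots,g(u_d))$,
with $g$ a polynomial of degree at most $n+1$ and $g(0)=0$,
form a linear space of dimension $n+1$.
A nonzero one generates an ideal of colength at most $(n+1)^d$.
So this space meets the cone $B$ only at the origin,
and $B$ has codimension at least $n+1$.
\end{pf}

\begin{proposition}
\label{map}
There are forms $f_j$ of degree $ca_j$ on $\bP^n$ such that
\[
\phi=(\ell_1^c:\cdots:\ell_s^c:f_0:\cdots:f_{k+1})
\]
is a finite morphism from $\bP^n$ to $P^\circ$ with $\phi^*A=\cO(c)$, and
\begin{itemize}
\item[(a)] the scheme $\phi^{-1}(x)$ is the reduced set $\{p_1,\ldots,p_r\}$;
\item[(b)] for $y\neq x$ the scheme $\phi^{-1}(y)$
has length at most $\lambda$.
\end{itemize}
\end{proposition}

\begin{pf}
Work in an affine chart containing all the $p_i$,
and prescribe the $1$-jets of the $f_j$ at each $p_i$ as follows.
All the values are $1$; we take $df_0=0$;
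and we take $df_1,\ldots,df_{k+1}$ independent,
the first $k$ of them restricting to a basis
of the cotangent space of $\Pi$.
Let $\cA$ be the affine space of tuples $f=(f_j)$ with these jets.

A finite scheme of length $l$ imposes independent conditions
on forms of degree at least $l-1$.
By the choice of the $a_j$, the space $\cA$ is therefore nonempty.
For the same reason, as $f$ varies in $\cA$,
its values at any $n+2$ further points are arbitrary,
and so is its $\lambda_0$-jet at any one further point.
We claim that a general $f\in\cA$ will do.
In the dimension counts below, all points are distinct from the $p_i$.

\medskip
\noindent\underline{The map is defined.}
If $(\ell^c(v),f(v))\notin U$, then $v\in\Pi$
and at least $k+1$ of the $f_j$ vanish at $v$.
These are $k+1$ conditions on $f$, and $v$ moves in dimension $k$;
so for general $f$ there is no such $v$.
Thus $\phi$ is a morphism to $P^\circ$.
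We have $\phi^*A=\cO(c)$, which is ample, and so $\phi$ is finite.

\medskip
\noindent\underline{The points of the fibers.}
If $\phi(v)=x$, then $v\in\Pi$
and $f(v)$ lies in a given $\bC^*$-orbit in $\bC^{k+2}$.
Again these are $k+1$ conditions,
so for general $f$ only the $p_i$ map to $x$.

Suppose that distinct points $v_0,\ldots,v_{n+1}$ have the same image.
If $v_0\in\Pi$, then all of them lie in $\Pi$,
and each $f(v_i)$ lies in the orbit of $f(v_0)$.
This gives $(k+1)(n+1)$ conditions against $k(n+2)$ parameters.
If $v_0\notin\Pi$, then by (\ref{hyp}) all the $v_i$ lie
in the $(k+1)$-plane spanned by $\Pi$ and $v_0$.
The coordinates of weight one determine the element of $\bC^*$
which must carry $f(v_0)$ to $f(v_i)$.
This gives $(k+2)(n+1)$ conditions against $n+(k+1)(n+1)$ parameters.
In both cases there are more conditions than parameters.
So for general $f$ a fiber over $y\neq x$ has at most $n+1$ points.

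\medskip
\noindent\underline{The local structure of the fibers.}
Let $I$ be the ideal at $v$ of the fiber through $v$.
A hyperplane of $\bC^{n+2}$ on which one coordinate is a nonzero constant
is transversal to the orbits,
and so it gives local analytic charts of $P^\circ$.
We use these charts to find generators of $I$.

Suppose first that $v\notin\Pi$, say $\ell_1(v)\neq0$,
and dehomogenize by setting $\ell_1=1$.
By (\ref{hyp}), $I$ contains the ideal of the $(k+1)$-plane $M$
spanned by $\Pi$ and $v$.
It also contains the functions $h_j=f_j-f_j(v)$.

Suppose next that $v\in\Pi$.
Some $f_j(v)$ is nonzero, say $f_0(v)$.
Let $u$ be the germ with $u^{a_0}=f_0/f_0(v)$ and $u(v)=1$.
Then $I$ is generated by $\ell_1^c,\ldots,\ell_s^c$ and by
\[
h_j=f_ju^{-a_j}-f_j(v),\qquad 1\leq j\leq k+1 .
\]
Here we put $M=\Pi$ if $c=1$, and $M=\bP^n$ otherwise.
In the second case $n=k+1$.

This last description is also valid at $v=p_i$, where $dh_j=df_j$.
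If $c=1$, these differentials and the $d\ell_j$
span the cotangent space of $\bP^n$;
if $s=1$, they span it by themselves.
So $I$ is the maximal ideal at $p_i$, which proves (a).

Now let $v$ be different from the $p_i$.
In every case $I$ contains the ideal of a linear space $M$
of some dimension $d\leq k+1$, together with $h_1,\ldots,h_d$.
If we fix $v$, the form $f_0$ and the value $f(v)$,
then the $\lambda_0$-jets of $h_1|_M,\ldots,h_d|_M$
are given by a surjective affine function of the remaining data.
By Lemma \ref{jets}, the $f$ for which $I$ has colength
greater than $\lambda_0$ have codimension at least $n+1$ in $\cA$.
Since $v$ moves in dimension $n$,
for general $f$ the colength is at most $\lambda_0$ at every $v$.
Together with the bound on the number of points, this proves (b).
\end{pf}

Let $X_0=\phi(\bP^n)$, an irreducible hypersurface of $P$
contained in $P^\circ$.

\begin{corollary}
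\label{lower}
We have $\eps(X_0,A;y)\geq c\,r^{-1/k}$ for every $y\in X_0$.
\end{corollary}

\begin{pf}
Let $H$ be the hyperplane class of $\bP^n$,
and let $E'$ be the exceptional divisor
of the blowup of $\bP^n$ along the scheme $\phi^{-1}(y)$.
This blowup maps onto the blowup of $X_0$ at $y$,
and $A-tE$ pulls back to $cH-tE'$.
So it suffices to show that $H-r^{-1/k}E'$ is nef.

If $y\neq x$, the fiber has length at most $\lambda$,
and its ideal sheaf is therefore generated by forms of degree $\lambda$.
Hence $\lambda H-E'$ is nef,
and $r^{-1/k}\leq1/\lambda$ by (\ref{hyp}).

If $y=x$, we must check that
$\deg C\geq r^{-1/k}\sum_i\mult_{p_i}C$
for every irreducible curve $C\subset\bP^n$.
For $C\subset\Pi$ this is Theorem \ref{nagata}.
Otherwise some hyperplane contains $\Pi$ but not $C$,
and B\'ezout's Theorem gives $\deg C\geq\sum_i\mult_{p_i}C$.
\end{pf}

\section{The Smoothing and the Global Constants}

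We keep the notation of the previous section.
By Lemma \ref{semicont}, the bound of Corollary \ref{lower}
survives in a very general deformation of $X_0$.
To keep it sharp we will smooth $X_0$
without lowering the multiplicity of one $k$-dimensional section.
That section plays the role of the singular fiber in Miranda's examples.

Let $F_0(z,x_0,\ldots,x_{k+1})$ be the equation of $X_0$,
let $D$ be its degree, and put $a=a_0\cdots a_{k+1}$.
Since $X_0\subset P^\circ$, a pure power of each $x_j$ appears in $F_0$;
hence $a$ divides $D$.
Let $P'=\bP(a_0,\ldots,a_{k+1})$ be the subspace $z_1=\cdots=z_s=0$ of $P$,
and let $V_0$ be the divisor cut by $F_0$ on $P'$.
By (\ref{degree}) we have $A^k\cdot V_0=D/a$.

\begin{lemma}
\label{mult}
The multiplicity of $V_0$ at $x$ is $\mu=rD/(c^ka)$.
\end{lemma}

\begin{pf}
The support of $V_0$ is the irreducible variety $\phi(\Pi)$,
so the cycles $V_0$ and $\phi_*[\Pi]$ are proportional.
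The second has degree $c^k$.
By Proposition \ref{map}(a) the maximal ideal of $x$
generates the reduced ideal of $p_1,\ldots,p_r$ on $\Pi$,
and so by the projection formula $\phi_*[\Pi]$ has multiplicity $r$ at $x$.
\end{pf}

Let $\Lambda$ be the linear system of all forms of degree $D$ on $P$
whose restriction to $P'$ vanishes to order at least $\mu$ at $x$.
It contains $X_0$.

\begin{lemma}
\label{smooth}
The general member of $\Lambda$ is smooth and lies in $P^\circ$.
\end{lemma}

\begin{pf}
It lies in $P^\circ$ because $X_0$ does.
The system contains the forms $z_i^D$.
It also contains the forms
\[
(x_j^{a_0}-x_0^{a_j})^{D/(a_0a_j)},\qquad 1\leq j\leq k+1 .
\]
Indeed there are at least three primes $a_i$, all larger than $r$,
so that $a/(a_0a_j)\geq r$ and therefore $D/(a_0a_j)\geq\mu$.
It follows that the base locus of $\Lambda$ is a finite subset of $P'$
on which no $x_j$ vanishes.
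By Bertini's Theorem the general member is smooth away from this set.

Since $D-1\geq a_0a_1$, there is a monomial $x_0^ix_1^j$ of degree $D-1$.
The form $z_1x_0^ix_1^j$ belongs to $\Lambda$,
and its differential is nonzero at every base point.
So the general member is smooth at the base points too.
\end{pf}

\begin{proposition}
\label{value}
A very general $X\in\Lambda$ is smooth, has $\Pic(X)=\bZ\cdot A$,
and satisfies
\[
\eps(A)=\eps(A;x)=c\,r^{-1/k}.
\]
\end{proposition}

\begin{pf}
The first two statements are Lemma \ref{smooth} and (\ref{pic}).
By Corollary \ref{lower} and Lemma \ref{semicont}
we have $\eps(A;y)\geq c\,r^{-1/k}$ for every $y\in X$.
On the other hand $X$ cuts on $P'$ a divisor $V$
with $A^k\cdot V=D/a$ and $\mult_xV\geq\mu$.
Viewing $V$ as a $k$-cycle on $X$, we get from (\ref{upper}) that
$\eps(A;x)^k\leq D/(a\mu)=c^k/r$.
\end{pf}

We can now prove Theorem \ref{global} and Corollary \ref{spectrum}.

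\medskip
\begin{pf}
Given $\alpha$ with $\alpha^k\in\bQ$,
choose a positive integer $t$ such that $r=t^k/\alpha^k$
is an integer and $r\geq\lambda^k$.
Proposition \ref{value} with $c=1$ gives a variety on which
$L=A^{\otimes t}$ has $\eps(L)=\eps(L;x)=t\,r^{-1/k}=\alpha$.
If $k=n-1$, then (\ref{hyp}) allows us to take $c=t$ instead,
and then $L=A$ has these properties.
This proves the theorem.

In the corollary, (b) implies (a)
by Lemma \ref{attained} and the equality case of (\ref{upper}).
If $X$ has Picard number one, every ample bundle is numerically
a positive integer multiple of a single ample bundle $L$,
so that $\eps(X)=\eps(L)$; thus (c) implies (b).
Finally, in (a) we may assume that $k\geq2$,
and then the theorem with $n=k+1$ gives (c).
\end{pf}

\section{Vanishing Orders of Weighted Polynomials}

For Theorem \ref{local} we still need the $n$-th roots of integers.
In general these can only be computed by the variety itself,
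so we must produce a maximal Seshadri constant
for every value of $L^n$, however small.
In this section we prove the estimate that this requires.
The operations on polygons that we use are due to OpenAI
\cite{openai2}, \cite{openai3}, and we follow the presentations in
\cite[Section 1]{LU2}, \cite{ito2}.
There they serve to separate ordinary jets;
we need a weighted statement, and so we give the argument.

Fix a positive integer $e$.
Given local coordinates $u_1,\ldots,u_n$ centered at a point
of a complex manifold, give them the weights $1,\ldots,1,e$.
Let $\nu_u(f)$ be the least weight of a monomial
in the Taylor series of $f$.
The function $\nu_u$ depends only on the $e$-jet of the coordinates.

\begin{definition}
Let $T\geq0$.
A finite-dimensional space $W$ of holomorphic functions
on a connected $n$-dimensional manifold is \emph{$T$-bounded}
if there are a point and coordinates $u$ centered at it such that
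$\nu_u(f)\leq T$ for every nonzero $f\in W$.
\end{definition}

The condition on $u$ says that a finite matrix of Taylor coefficients
has rank $\dim W$.
The $e$-jets of coordinate systems form a connected complex manifold.
So if the condition holds for one jet,
it holds outside a proper analytic subset.
In particular $T$-boundedness is unaffected by restriction
to a connected open subset.
It is inherited by subspaces.
Also, if bases of spaces $W_\tau$ converge locally uniformly
to a basis of a $T$-bounded space,
then $W_\tau$ is $T$-bounded for small $\tau$.

\begin{lemma}
\label{initial}
Let $\xi$ be coordinates near the origin of $\bC^j$,
with positive real weights,
and let $y$ be the coordinates of $(\bC^*)^{n-j}$.
Let $W=\bigoplus_\gamma W_\gamma y^\gamma$,
where the $W_\gamma$ are spaces of functions of $\xi$,
and let $W'_\gamma$ be spanned by the parts of lowest weight
of the elements of $W_\gamma$.
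If $\bigoplus_\gamma W'_\gamma y^\gamma$ is $T$-bounded, then so is $W$.
\end{lemma}

\begin{pf}
Take bases of the $W_\gamma$ adapted to the filtration by weight;
their lowest parts are bases of the $W'_\gamma$.
Multiply each $\xi_i$ by $\tau>0$ raised to its weight,
and divide each basis element by the corresponding lowest power of $\tau$.
As $\tau\to0$ the result converges locally uniformly to the lowest part.
\end{pf}

Denote by $\Delta(l_1,\ldots,l_n)$ the simplex with vertices at the origin
and at distance $l_i$ along the $i$-th positive axis.
Let $W(l_1,\ldots,l_n)$ be the span of the monomials
whose exponents lie in it.

\begin{proposition}
\label{move}
Suppose that $w\geq\max\{2l_1,3l_2\}$.
If $W(w,l_1l_2/w,l_3,\ldots,l_n)$ is $T$-bounded,
then so is $W(l_1,\ldots,l_n)$.
\end{proposition}

\begin{pf}
For $\gamma=(\gamma_3,\ldots,\gamma_n)\in\bZ_{\geq0}^{n-2}$
put $\kappa=\kappa(\gamma)=1-\sum_i\gamma_i/l_i$.
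For a convex polygon $K\subset\bR^2$ let $W_K$ be spanned
by the Laurent monomials with exponents $(\delta,\gamma)$,
where $\kappa(\gamma)\geq0$ and $\delta\in\kappa(\gamma)K\cap\bZ^2$.
Write $K\to K'$ if the $T$-boundedness of $W_{K'}$ implies that of $W_K$.
We must show that $\Delta(l_1,l_2)\to\Delta(w,l_1l_2/w)$.

A monomial change of coordinates gives $K\to g(K)$
for $g\in\mathrm{GL}_2(\bZ)$.
We also have $K\to K'$ when $K'$ is the \emph{vertical compression} of $K$,
obtained by sliding each vertical chord
until its lower end is on the horizontal axis.
Indeed the span of $i+1$ consecutive powers of one variable
has vanishing orders $0,\ldots,i$ at the point $1$,
and Lemma \ref{initial} applies.
The same holds for horizontal compression.

Put
\[
h=\min\{l_1/3,\,l_2/2\},\qquad \beta=\max\{2l_1,3l_2\}=l_1l_2/h .
\]
Write $w=q+Jh$ with $J\in\bZ$ and $0<q\leq h$,
and put $p=\beta-q$; it is positive because $\beta\geq6h$.
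We claim that $\Delta(l_1,l_2)\to Q$,
where $Q$ is the convex quadrilateral with vertices
$(0,0)$, $(p,0)$, $(h,h)$, $(0,q)$.

Call the first two variables $t_1,t_2$,
and give $t_i$ the degree $1/l_i$.
The nodal cubic $G=t_2^2-t_1^2(1+t_1)$ has degree $1/h$.
Choose analytic coordinates $\xi,\eta$ at the node with $G=\xi\eta$,
and give them the weights $1/p$ and $1/q$.
Let $f\neq0$ be a polynomial of degree at most $\kappa$,
and write $f=G^if'$ with $f'$ prime to $G$.
Then $f'$ has degree at most $\sigma=\kappa-i/h$.
Its pullback by the parametrization $(v^2-1,\,v(v^2-1))$ of the cubic
is a nonzero polynomial in $v$ of degree at most $\beta\sigma$.
So the orders of $f'$ along the two branches
add up to at most $(p+q)\sigma$.
Hence the series of $f'$ contains a pure power of $\xi$ or of $\eta$
of weight at most $\sigma$.
The exponents of the lowest part of $f$ therefore lie in
\[
(i,i)+\sigma\Delta(p,q)\subset\kappa Q,
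\]
and Lemma \ref{initial} proves the claim.

We now transform $Q$ as in the following table,
in which $(X,Y)$ are the coordinates of $\bR^2$.
The fourth line uses that $w-q\geq p$.
\begin{center}
\begin{tabular}{l|l}
operation & vertices of the result \\ \hline
$(X,Y)\mapsto(X-Y,Y)$ & $(0,0),\ (p,0),\ (0,h),\ (-q,q)$ \\
vertical compression & $(-q,0),\ (p,0),\ (0,h)$ \\
$(X,Y)\mapsto(X+JY,Y)$ & $(-q,0),\ (p,0),\ (w-q,h)$ \\
vertical compression & $(-q,0),\ (w-q,0),\ (p,h\beta/w)$ \\
horizontal compression & $(0,0),\ (w,0),\ (0,h\beta/w)$
\end{tabular}
\end{center}
Since $h\beta=l_1l_2$, the last polygon is the one required.
\end{pf}

\begin{corollary}
\label{orders}
Let $N$ be a positive integer, let $a_1,\ldots,a_n\geq3$ be integers,
and put $m=N^{1/n}$ and $e=Na_1\cdots a_n$.
Let $R_d$ be the space of polynomials in $x_1,\ldots,x_n$
of degree at most $d$, where $x_i$ has degree $a_i$.
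Then there are a point of $\bC^n$ and coordinates $u$ centered at it
such that $\nu_u(f)\leq dm$ for all $d\geq0$ and all nonzero $f\in R_d$.
\end{corollary}

\begin{pf}
By Baire's Theorem it suffices to show, for each $d\geq1$, that
$R_d=W(d/a_1,\ldots,d/a_n)$ is $dm$-bounded.
If two of the lengths $l_i,l_j$ are at most $d/3$,
Proposition \ref{move} with $w=dm$ replaces them
by $dm$ and $l_il_j/(dm)$, and the latter is again at most $d/3$.
The product of the lengths does not change.
After $n-1$ such steps we reach $W(dm,\ldots,dm,dm/e)$.
This space is spanned by monomials of weight at most $dm$,
so the standard coordinates at the origin show that it is $dm$-bounded.
\end{pf}

\section{The Roots of Integers and the Proof of Theorem \ref{local}}

We turn Corollary \ref{orders} into a statement on ordinary multiplicities
by passing to a cyclic cover.
For surfaces this device is due to Rollenske \cite{rollenske}.
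The weighted base is what allows the degree of the cover to be large
while $L^n$ stays small.

We use two facts on Newton--Okounkov bodies.
Let $L$ be ample on a smooth projective $n$-fold.
Fix algebraic local coordinates at a point,
and order the monomials first by degree and then lexicographically.
Let $\Delta$ be the closure of the set of points $\delta/d$,
where $\delta$ is the least exponent of a nonzero section of $L^{\otimes d}$.
Then $\Delta$ is a convex body of volume $L^n/n!$ \cite{KK}.
If $\Delta=\Delta(m,\ldots,m)$, then $\eps(L;y)\geq m$
for very general $y$;
this is a case of \cite[Theorem 5.8]{ito1}
(see also \cite[Theorem 3.2]{ito2}).

\begin{proposition}
\label{top}
For all $n\geq3$ and $N\geq1$ there is a smooth projective $n$-fold $X$
with $\Pic(X)=\bZ\cdot A$, where $A$ is ample and $A^n=N$,
such that $\eps(A;y)=N^{1/n}$ for very general $y\in X$.
\end{proposition}

\begin{pf}
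Choose distinct odd primes $a_1,\ldots,a_n$
and a prime $b$ larger than all of them.
Let $m$, $e$, the point $o=(o_1,\ldots,o_n)$ and the coordinates $u$
be as in Corollary \ref{orders}.
Since only their $e$-jets matter,
we may assume that the $u_i$ are polynomials
of ordinary degree at most $e$; then $u_n\in R_{eb}$.
Homogenize $u_n$ to degree $eb$ with a variable $x_0$ of weight one,
and let $F$ be the sum of this form and a general linear combination of
\[
(x_i-o_ix_0^{a_i})^{eb/a_i},\qquad 1\leq i\leq n .
\]
These last forms vanish to order greater than $e$ at $o$,
so that $F$ has the same $e$-jet there as $u_n$.
Their common zeros in $\bC^{n+1}\setminus\{0\}$ form the orbit of $(1,o)$.
By Bertini's Theorem $F=0$ is smooth away from the origin,
and it contains none of the axes of $x_1,\ldots,x_n$.

It follows that the hypersurface
\[
X=\{z^e=F\}\subset\bP(1,a_1,\ldots,a_n,b)
\]
is smooth and lies in $P^\circ$.
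By (\ref{degree}) and (\ref{pic}) we have $A^n=N$ and $\Pic(X)=\bZ\cdot A$.
The homogeneous coordinate ring of $X$ is normal,
so that in the chart $x_0=1$
\[
H^0(X,A^{\otimes d})=\bigoplus_{i=0}^{e-1}z^iR_{d-ib},
\]
where $R_j=0$ for $j<0$.

At the point $x\in X$ over $o$,
the functions $u_1,\ldots,u_{n-1},z$ are local coordinates.
Expand a nonzero $f\in R_{d-ib}$ in $u_1,\ldots,u_{n-1},F$
and substitute $F=z^e$.
We find that $z^if$ vanishes at $x$ to order
\[
i+\nu_u(f)\leq i+(d-ib)m\leq dm .
\]
Different values of $i$ give exponents of $z$ which differ modulo $e$,
so the summands cannot cancel.
Thus no nonzero section of $A^{\otimes d}$
vanishes at $x$ to order greater than $dm$.
The Newton--Okounkov body at $x$ is therefore contained
in $\Delta(m,\ldots,m)$.
Both have volume $N/n!$, so they are equal.
Hence $\eps(A;y)\geq m$ for very general $y$,
and (\ref{upper}) with $V=X$ gives equality.
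\end{pf}

Theorem \ref{local} now follows.

\medskip
\begin{pf}
Suppose that $\alpha=\eps(L;y)$ on a smooth $n$-fold $X$,
and let $V$ be a subvariety through $y$, of dimension $k\geq1$,
for which (\ref{upper}) is an equality.
Then $\alpha^k\in\bQ$;
if $k=n$, then $V=X$ has multiplicity one and $\alpha^n=L^n\in\bZ$.
Conversely, the numbers with $\alpha^k\in\bQ$ for some $k\leq n-1$
are realized by Theorem \ref{global},
and those with $\alpha^n\in\bZ$ by Proposition \ref{top}.
\end{pf}

\end{document}
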